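\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape\ }{\par\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Nram}{N^{\mathrm{ram}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\title{Transference inequalities and number fields\\ with primitive Galois group}
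\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Number fields of degree $n$ whose Galois group is primitive, but is neither $A_n$ nor $S_n$, are expected to be rare. We prove that there are $O_n(X^{C(\log n)^2/\sqrt n})$ of them with discriminant at most $X$, where $C$ is an absolute constant. The previous exponent, due to R.~Lemke Oliver, was $C\log n$. This settles the uniform exponent conjecture for these groups, with an exponent that is optimal up to the factor $(\log n)^2$ for infinitely many $n$. It follows that almost all fields of a given large prime degree $n$ have group $A_n$ or $S_n$. We also lower the exponent for Galois fields of degree $n$ from $O(n^{-1/2})$ to $n^{-2/3+o(1)}$. The proof adapts the way in which V.~Bangert and M.~Katz combine W.~Banaszczyk's transference theorem with the integrality of products.
\end{abstract}

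\section{Introduction}

The embeddings of a number field of degree $n$ give rise to two objects. One is a lattice in euclidean $n$-space, whose covolume is the square root of the absolute discriminant. The other is a transitive permutation group of degree $n$. G.~Malle's conjecture \cite{Mal} predicts from the group how many fields have discriminant at most $X$. For primitive groups other than $A_n$ and $S_n$, the predicted exponent of $X$ tends to zero as $n$ grows. The exponent in the literature tends to infinity.

We show that the exponent does tend to zero, using an argument from systolic geometry. To bound products of stable systoles, V.~Bangert and M.~Katz \cite[section 4]{BK}, extending a calculation of M.~Gromov, combine three observations. A transference theorem of W.~Banaszczyk supplies a \emph{spanning} system of short lattice vectors. A nonzero multilinear form cannot vanish on such a system. Finally, a nonzero value of the form is bounded below by integrality, and above by the product of the norms. We apply this scheme to rings of integers, with the derivatives of an auxiliary polynomial in the role of the cup product, cf.\ (\ref{upper}) and (\ref{lower}) below. The polynomial is chosen so that its divisibility at the ramified primes almost cancels the covolume, for many fields at once.

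Two further ideas are borrowed. Selecting monomials by a law of large numbers, and then differentiating along lattice vectors, is familiar from the proofs of Roth's theorem and of the subspace theorem, see \cite{Sch1,FW}. Covering the points of a small box by an algebraic set goes back to E.~Bombieri and J.~Pila \cite{BP}.

We now fix the terminology. Throughout, $n\ge2$, the group $G\le S_n$ is transitive, and $\Qbar\subset\CC$.

\begin{definition}
A \emph{$G$-field} is a number field $K$ of degree $n$ whose embeddings $\sigma_1,\dots,\sigma_n:K\to\Qbar$ can be numbered so that $\Gal(\Qbar/\QQ)$ permutes them with image $G$. We write $D_K$ for the absolute value of the discriminant of $K$, and $R_K$ for the product of the primes dividing $D_K$.
\end{definition}

Counting up to isomorphism, we set, for $X,R\ge1$,
\begin{align*}
N(G,X)&=\#\{G\text{-fields }K \mid D_K\le X\},\\
\Nram(G,R)&=\#\{G\text{-fields }K \mid R_K\le R\}.
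\end{align*}
The group $G$ is primitive exactly when a $G$-field has no subfields other than $\QQ$ and itself. This is automatic if $n$ is prime.

\begin{definition}
The \emph{index} $\ind(g)$ of $g\in S_n$ is $n$ minus the number of cycles of $g$, fixed points included. The least index of an element $g\ne1$ of $G$ is denoted by $\ind(G)$.
\end{definition}

The constants implied by $\ll$, $\gg$, $\asymp$ and $O(\ )$ in our estimates depend only on $n$. The letter $C$ stands for an absolute constant, not always the same one. We abbreviate
\[
L=\log|G|\ \ge\ \log n .
\]

\section{Statement of main results}

A folklore conjecture says that the number of fields of degree $n$ with $D_K\le X$ grows linearly in $X$. Upper bounds were proved by W.~Schmidt \cite{Sch2} with exponent $(n+2)/4$, by J.~Ellenberg and A.~Venkatesh \cite{EV} with exponent $\exp(C\sqrt{\log n})$, and by J.-M.~Couveignes \cite{Cou} with exponent $C(\log n)^3$. R.~Lemke Oliver and F.~Thorne \cite{LT2} obtained
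\begin{equation}\label{LOT}
\#\{K\mid [K:\QQ]=n,\ D_K\le X\}\ll X^{C(\log n)^2}.
\end{equation}
Since $D_K\ll R_K^{\,n-1}$, this bounds $\Nram(G,R)$ with exponent $Cn(\log n)^2$. When $G$ has moderate order, we replace this exponent by roughly its square root.

\begin{theorem}\label{A}
For every transitive group $G\le S_n$ we have
\[
\Nram(G,R)\ll R^{\,C(\sqrt{nL}\,\log n+L^3)},\qquad L=\log|G|,
\]
with an absolute constant $C$.
\end{theorem}

The \emph{uniform exponent conjecture}, so named in \cite{LO1}, asserts that (\ref{LOT}) holds with an exponent independent of $n$. Lemke Oliver proved the corresponding statement for $N(G,X)$ when $G$ is solvable, sporadic, exceptional, or classical of bounded rank. For an arbitrary primitive group $G\ne A_n,S_n$ he obtained
\begin{equation}\label{LO}
N(G,X)\ll X^{C\log n},
\end{equation}
see \cite[Theorems 1.2 and 1.6]{LO1}. This left the conjecture open for classical groups of unbounded rank and for affine groups of unbounded dimension. An exponent tending to zero was known for certain types of primitive groups, by comparison with fields of much smaller degree \cite{Bha,LO1}. The classical and the affine groups are not among these types. Our main result covers all of them.

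\begin{theorem}\label{B}
Let $G\le S_n$ be primitive, with $G\ne A_n,S_n$. Then
\[
N(G,X)\ll X^{C(\log n)^2/\sqrt n}
\]
with an absolute constant $C$. For infinitely many $n$ there is such a group with $N(G,X)\gg X^{1/(3\sqrt n)}$ as $X\to\infty$.
\end{theorem}

In particular, the uniform exponent conjecture holds for all primitive groups other than $A_n$ and $S_n$. It is known, cf.\ \cite{EV,BSW}, that
\begin{equation}\label{Snlower}
N(S_n,X)\gg X^{1/2}\qquad (X\to\infty).
\end{equation}
Comparing the two exponents, we obtain the following consequence of Malle's conjecture unconditionally.

\begin{corollary}\label{C}
There is an $n_0$ with the following property. If $n\ge n_0$, then among the fields of degree $n$ without intermediate subfields, ordered by discriminant, those with group $A_n$ or $S_n$ have density one. If $n\ge n_0$ is prime, they have density one among all fields of degree $n$.
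\end{corollary}

Building on M.~Bhargava's work \cite{Bha}, Lemke Oliver \cite[Corollary 1.3]{LO1} showed that $O(H^{n-cn/\log n})$ monic irreducible integer polynomials of degree $n$ and height at most $H$ have group different from $A_n$ and $S_n$, where $c>0$ is absolute. The primitive groups contribute much less.

\begin{corollary}\label{D}
The number of monic irreducible polynomials in $\ZZ[x]$ of degree $n$, with coefficients at most $H$ in absolute value and with primitive Galois group different from $A_n$ and $S_n$, is $O(H^{C\sqrt n(\log n)^2})$.
\end{corollary}

For Galois fields of degree $n>4$, Ellenberg and Venkatesh \cite{EV} proved an upper bound with exponent $3/8+\varepsilon$. Lemke Oliver \cite{LO2} reached the exponent $C/\sqrt n$. Applying Theorem \ref{A} along a chief series, we improve the power of $n$.

\begin{theorem}\label{E}
The number of Galois extensions $K/\QQ$ of degree $n$ with $D_K\le X$ is
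\[
O\bigl(X^{Cn^{-2/3}(\log n)^{5/2}}\bigr).
\]
\end{theorem}

These results have definite limits. They say nothing new about $A_n$ and $S_n$ in their natural action, so they do not prove the full uniform exponent conjecture. The constants $C$ are large, so the improvements concern large degrees. We work over $\QQ$, whereas \cite{LO1,LO2} allow any base field. Moreover, for an individual group Malle's exponent $1/\ind(G)$ may be as small as $1/(n-1)$, which suggests the following.

\begin{question}
Does Theorem \ref{A} hold with an exponent bounded by a polynomial in $\log|G|$?
\end{question}

Section 3 contains arithmetic preliminaries, and transference is applied in section 4. The auxiliary polynomials are constructed in section 5 and used in section 6. We prove Theorem \ref{A} in section 7, Theorem \ref{B} and its corollaries in section 8, and Theorem \ref{E} in section 9. Only the last two sections depend on the classification of finite simple groups.

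\section{Some arithmetic preliminaries}

Let $K$ be a $G$-field, with its embeddings numbered as in the definition, and put
\[
\Lambda_K=\{(\sigma_1\alpha,\dots,\sigma_n\alpha)\mid\alpha\in\mathcal O_K\}\subset\CC^n .
\]
The group $G$ acts on $\CC^n$ by permuting the coordinates $z_1,\dots,z_n$. If $\gamma\in\Gal(\Qbar/\QQ)$ is applied to each coordinate, there is a $g_\gamma\in G$ such that
\begin{equation}\label{galois}
\gamma(v)=g_\gamma v\qquad\text{for all }v\in\Lambda_K .
\end{equation}
A prime $p>n$ is at most tamely ramified in $K$, and $\ord_pD_K=\ind(g)$, where $g$ generates the image in $G$ of an inertia group at $p$. For $p\le n$ we have $\ord_pD_K\ll1$. Hence
\begin{equation}\label{DR}
R_K^{\,\ind(G)}\ll D_K\ll R_K^{\,n-1}.
\end{equation}

By a \emph{frame} we mean a basis $\ell_1,\dots,\ell_n$ of the space of linear forms on $\CC^n$. A \emph{weighted frame} is a frame together with a vector $w\in[-1,1]^n$. We write $\bar w=\frac1n\sum_iw_i$.

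Let $c\in G$ correspond to complex conjugation under (\ref{galois}). The \emph{real frame} $\ell^c_1,\dots,\ell^c_n$ consists of the form $z_i$ for each fixed point $i$ of $c$, and of the two forms
\[
(z_i+z_{i'})/\sqrt2,\qquad (z_i-z_{i'})/\sqrt{-2}
\]
for each $2$-cycle $(i\,i')$ of $c$. It maps the real span $\{z\mid \bar z=cz\}$ of $\Lambda_K$ isometrically onto $\RR^n$. In this way $\Lambda_K$ becomes a lattice in $\RR^n$ of covolume $\sqrt{D_K}$. We denote by $\lambda_i(\Lambda)$ the euclidean successive minima of a lattice $\Lambda$, and by $\Lambda^*$ its dual. The next estimate is standard, cf.\ \cite{PR}.

\begin{lemma}\label{minima}
We have $\lambda_1(\Lambda_K)\,\lambda_1(\Lambda_K^*)\ge nD_K^{-1/n}$.
\end{lemma}

\begin{proof}
For $\alpha\in K$, the inequality of the arithmetic and geometric means gives $\sum_i|\sigma_i\alpha|^2\ge n|N_{K/\QQ}\alpha|^{2/n}$. A nonzero integer has absolute norm at least $1$. The lattice $\Lambda_K^*$ is the complex conjugate of the image of the inverse different, whose nonzero elements have absolute norm at least $1/D_K$.
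\end{proof}

At the finite primes we use Lagrange resolvents. Let $g\in G$ have order $e$, and let $\chi$ be an isomorphism from the group of $e$-th roots of unity onto $\frac1e\ZZ/\ZZ$. For each cycle of $g$, of length $e'$ and with least element $i$, and for each $e'$-th root of unity $\zeta$, set
\[
\ell(z)=\sum_{s=0}^{e'-1}\zeta^{-s}(g^sz)_i ,\qquad\text{so that}\quad \ell(gz)=\zeta\,\ell(z).
\]
Give this form the weight in $[0,1)$ that represents $\chi(\zeta)$. We call the result an \emph{inertial frame}. A cycle of length $e'$ contributes the weights $0,1/e',\dots,(e'-1)/e'$, so that $\bar w=\ind(g)/(2n)$.

There are at most $|G|^2$ inertial frames, and Galois conjugation permutes them. The matrix of such a frame consists of Vandermonde blocks in roots of unity of order at most $n$. Its entries, and those of its inverse, are therefore integral at all places above primes $p>n$.

\begin{lemma}\label{inertia}
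Let $K$ be a $G$-field, let $p>n$ be prime, and let $\nu$ be a valuation of $\Qbar$ with $\nu(p)=1$. Then there is an inertial frame with $\bar w=\ord_p(D_K)/(2n)$ such that
\[
\nu(\ell_i(v))\ge w_i\qquad\text{for all }v\in\Lambda_K\text{ and all }i .
\]
\end{lemma}

\begin{proof}
The inertia group $I$ of $\nu$ acts on $\Lambda_K$ through a quotient whose order $e$ is prime to $p$. Tame inertia is procyclic, so this is the only quotient of $I$ of order $e$. Thus $I$ acts on the $e$-th roots of $p$ through the same quotient. It fixes the $e$-th roots of unity.

Choose $\gamma\in I$ generating the quotient, and $\pi$ with $\pi^e=p$. Then $\eta=\gamma(\pi)/\pi$ is a primitive $e$-th root of unity. Take $g=g_\gamma$, and define $\chi$ by $\chi(\eta)=1/e$. Let $\ell$ be a form of the resulting frame belonging to $\zeta=\eta^m$, where $0\le m<e$. Then $\ell(v)/\pi^m$ is fixed by $I$. Hence either $\ell(v)=0$ or $\nu(\ell(v))\in m/e+\ZZ$. Since $\ell(v)$ is an algebraic integer, $\nu(\ell(v))\ge m/e$.
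\end{proof}

Polynomial invariants were introduced into the subject in \cite{EV}, see also \cite{Dum}. Their construction from a base of $G$ is due to Lemke Oliver \cite{LO1}. A crude version is enough for us.

\begin{lemma}\label{invariants}
There are $G$-invariant polynomials $F_1,\dots,F_n\in\ZZ[z_1,\dots,z_n]$, of degree at most $d_0\le CL^2$, whose Jacobian determinant is not identically zero.
\end{lemma}

\begin{proof}
Choose indices $i_1,i_2,\dots$, each of them moved by the pointwise stabilizer of the preceding ones. After $q\le\log_2|G|$ steps that stabilizer is trivial. Let $\xi\in\ZZ^n$ have the entry $s$ in position $i_s$ for $1\le s\le q$, and $0$ elsewhere. Set
\[
\psi(z)=\prod_{s=1}^q\ \prod_{t=0}^{s-1}(z_{i_s}-t).
\]
If $\psi(g\xi)\ne0$, then $(g\xi)_{i_s}\ge s$ for all $s$. This forces $g\xi=\xi$, and hence $g=1$. Now let
\[
F_i(z)=\sum_{g\in G}\psi(gz)^2\bigl((gz)_i-\xi_i\bigr).
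\]
The degree of $F_i$ is at most $q(q+1)+1$. Its differential at $\xi$ is $\psi(\xi)^2dz_i$, and $\psi(\xi)\ne0$.
\end{proof}

\section{Transference and the choice of a box}

Banaszczyk \cite[Theorem 2.1]{Ban} proved that every lattice $\Lambda\subset\RR^n$ satisfies
\begin{equation}\label{transference}
\lambda_n(\Lambda)\,\lambda_1(\Lambda^*)\le n .
\end{equation}
We need $n$ independent vectors of $\Lambda_K$ in a body whose volume is comparable to the covolume. A ball will not do in general, but a coordinate box will. That a diagonal matrix can equalize the successive minima of a lattice is known from work of C.~McMullen \cite{McM} and O.~Solan \cite{Sol}. We need only approximate equality, but with a bound on the matrix. This follows from (\ref{transference}).

\begin{lemma}\label{box}
Let $\Lambda\subset\RR^n$ be a lattice, and set $\beta(\Lambda)=\lambda_1(\Lambda)\lambda_1(\Lambda^*)$. There is a diagonal matrix $A$, with diagonal entries between $1$ and $n^2/\beta(\Lambda)^2$, such that
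\[
\lambda_n(A\Lambda)\le n^{4n}\lambda_1(A\Lambda).
\]
\end{lemma}

\begin{proof}
Put $T=n^4$ and $\lambda_i=\lambda_i(\Lambda)$. If $\lambda_{m+1}<T\lambda_m$ for all $m$, the identity matrix will do. Suppose that $\lambda_{m+1}\ge T\lambda_m$, and let $E$ be the span of $m$ independent lattice vectors of length at most $\lambda_m$.

Choose a set $I$ of $m$ coordinates for which the Pl\"ucker coordinate of $E$ is largest in absolute value, and let $I'$ be its complement. By Cramer's rule, $E$ is a graph $x_{I'}=Bx_I$, where the entries of $B$ lie in $[-1,1]$. Then $E^\perp$ is the graph $x_I=-B^{\mathsf T}x_{I'}$. Consequently
\begin{equation}\label{graph}
|x|\le n|x_I|\quad\text{on }E,\qquad |x|\le n|x_{I'}|\quad\text{on }E^\perp .
\end{equation}
Let $A_1$ multiply the coordinates in $I$ by $T$ and fix the others. Then $A_1'=TA_1^{-1}$ does the same for $I'$. Neither map shortens any vector.

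A vector of $\Lambda$ outside $E$ has length at least $\lambda_{m+1}\ge T\lambda_1$. Together with (\ref{graph}), this gives
\[
\lambda_1(A_1\Lambda)\ge (T/n)\,\lambda_1(\Lambda).
\]
A vector $x\in\Lambda^*$ outside $E^\perp$ has a nonzero integer inner product with one of the vectors spanning $E$. By (\ref{transference}),
\[
|x|\ge1/\lambda_m\ge T/\lambda_n\ge(T/n)\,\lambda_1(\Lambda^*).
\]
Using (\ref{graph}) again, we get $\lambda_1(A_1'\Lambda^*)\ge(T/n)\lambda_1(\Lambda^*)$. Since $(A_1\Lambda)^*=T^{-1}A_1'\Lambda^*$, it follows that
\[
\beta(A_1\Lambda)\ge (T/n^2)\,\beta(\Lambda)=n^2\beta(\Lambda).
\]
Repeat this step as long as possible. By (\ref{transference}) we always have $\beta\le n$, so the process stops after $s$ steps, where $n^{2s}\beta(\Lambda)\le n$. The product $A$ of the matrices used has diagonal entries between $1$ and $T^s\le n^2/\beta(\Lambda)^2$.
\end{proof}

Until the end of section 7 we assume that $R$ is large in terms of $n$. This is harmless, by (\ref{DR}) and Hermite's finiteness theorem.

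\begin{corollary}\label{type}
Let $K$ be a $G$-field with $R_K\le R$. There are numbers $a_1,\dots,a_n\in[R^{-3},R^3]$, each an integer power of $2$, and linearly independent vectors $v_1,\dots,v_n\in\Lambda_K$, such that
\begin{equation}\label{boxeq}
a_1\cdots a_n\asymp\sqrt{D_K},\qquad |\ell^c_i(v_s)|\ll a_i\quad(1\le i,s\le n).
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma \ref{box} to $\Lambda_K$. By Lemma \ref{minima}, the diagonal entries $A_{ii}$ lie in $[1,D_K^{2/n}]$. Minkowski's theorem gives $\lambda_n(A\Lambda_K)\ll\mu$, where $\mu^n=\sqrt{D_K}\det A$. Round each $\mu/A_{ii}$ to a power of $2$, and call it $a_i$. Then (\ref{boxeq}) holds, and $R^{-2}\ll a_i\ll R^{5/2}$ by (\ref{DR}).
\end{proof}

We fix such data for every $K$, and call $(c,a_1,\dots,a_n)$ the \emph{type} of $K$. There are $O((\log R)^n)$ types. A type determines linear coordinates on $\CC^n$,
\[
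u(z)=\bigl(\ell^c_1(z)/a_1,\dots,\ell^c_n(z)/a_n\bigr),
\]
in which the vectors $v_s$ of all fields of that type are real and of length $O(1)$.

The vectors $v_1,\dots,v_n$ form a basis of $\CC^n$. A nonzero polynomial of bounded degree therefore cannot vanish on all their combinations with integer coefficients in a suitable bounded range. Hence we can choose $y_K\in\Lambda_K$ such that
\begin{equation}\label{yK}
|u(y_K)|\ll1,\qquad \det\Bigl(\frac{\partial F_i}{\partial z_s}(y_K)\Bigr)\ne0,
\end{equation}
and such that the coordinates of $y_K$ are distinct. The first coordinate then generates $\sigma_1(K)$, so $y_K$ determines $K$. It remains to count the points $y_K$.

\section{Balanced polynomials}

We set
\[
\tau=24\sqrt{L/n},\qquad j_0=\lceil64L\rceil>40 .
\]
In this section and the next we assume that $j_0\le n$. For an integer $d\ge n$, let $h=\binom{d+n}{n}$ be the number of exponents $b\in\ZZ_{\ge0}^n$ with $b_1+\dots+b_n\le d$. Put
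\[
k=\Bigl\lceil\Bigl(1-\frac{j_0}{8n}\Bigr)d\Bigr\rceil,\qquad
r_j=\Bigl\lceil\Bigl(1-\frac{j}{2n}\Bigr)d\Bigr\rceil\quad(j_0\le j\le n).
\]
Since $k-r_j\ge 3dj/(8n)-1$ and $j>40$, we have
\begin{equation}\label{gap}
k-r_j-\frac dn\ge\frac{dj}{4n}.
\end{equation}

\begin{definition}
An exponent $b$ is \emph{balanced} for $w\in[-1,1]^n$ if $|w\cdot b-\bar wd|\le\tau d$. A polynomial of degree at most $d$ is \emph{balanced} for a weighted frame if it is a linear combination of monomials $\ell_1^{b_1}\cdots\ell_n^{b_n}$ with balanced exponents.
\end{definition}

\begin{lemma}\label{count}
If $d$ is large enough in terms of $n$, then the following hold.
\begin{enumerate}
\item[(a)] For every $w\in[-1,1]^n$, at most $h/(20|G|^2)$ exponents are not balanced.
\item[(b)] For $j_0\le j\le n$, more than $h/2$ exponents satisfy $b_{j+1}+\dots+b_n\le r_j$.
\item[(c)] The number $J=|G|\binom{k+n}{n}$ satisfies $2(n+1)J\le h/3$.
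\end{enumerate}
\end{lemma}

\begin{proof}
As $d\to\infty$, the points $b/d$ become equidistributed in the simplex $\{x_i\ge0,\ x_1+\dots+x_n\le1\}$, uniformly with respect to convex subsets. Put $x_0=1-x_1-\dots-x_n$. A uniformly random point of the simplex is given by $x_i=E_i/(E_0+\dots+E_n)$, where the $E_i$ are independent exponential variables of mean one.

(a) We have $w\cdot x-\bar w=\sum_{i=0}^n\omega_ix_i$, where $\omega_0=-\bar w$ and $\omega_i=w_i-\bar w$ for $i\ge1$. Here $|\omega_i|\le2$ and $|\sum_i\omega_i|\le1$. In particular, we may assume that $\tau<2$. Let $t=\tau/32$. Since $(1-s)^{-1}\le e^{s+s^2}$ for $|s|\le\frac12$, Markov's inequality gives
\begin{align*}
\Pr\Bigl(\sum_i(\omega_i-\tau)E_i>0\Bigr)
&\le\prod_i\bigl(1-t(\omega_i-\tau)\bigr)^{-1}\\
&\le\exp\bigl(t-(n+1)(t\tau-16t^2)\bigr)\le e^{1/16}\,e^{-\tau^2n/64}.
\end{align*}
The same holds with $-\omega_i$ in place of $\omega_i$. So the event $|w\cdot x-\bar w|>\tau$ has probability at most $3|G|^{-9}$, which is less than $1/(20|G|^2)$.

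(b) The variable $Y=x_0+\dots+x_j$ has mean $\mu=(j+1)/(n+1)\ge j/n$ and variance $\mu(1-\mu)/(n+2)\le\mu^2/(j+1)$. By Chebyshev's inequality, $Y\ge j/(2n)$ with probability at least $1-4/(j+1)>\frac12$.

(c) The ratio $J/h$ tends to $|G|(1-j_0/(8n))^n\le|G|^{-7}\le n^{-7}$, which is less than $1/(6(n+1))$.
\end{proof}

We fix such a $d$, depending only on $n$. The largest absolute value of a coefficient of a polynomial $f$ is denoted by $\|f\|$. Given a type, we put
\[
Q=(a_1\cdots a_n)^{d/n},
\]
so that $Q\asymp D_K^{d/(2n)}$ for every field $K$ of that type.

\begin{lemma}\label{balanced}
For each type there are at least $\frac9{10}h$ linearly independent polynomials in $\ZZ[z_1,\dots,z_n]$, of degree at most $d$ and with coefficients $O(1)$, such that every integer combination $f$ of them has the following properties.
\begin{enumerate}
\item[(i)] For each $g\in G$, the polynomial $f_g$ defined by $f_g(u(z))=f(gz)$ satisfies
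\[
\|f_g\|\ll\|f\|\,QR^{3\tau d}.
\]
\item[(ii)] Let $K$ be a field of the given type. Then every nonzero coefficient of the polynomial $f(y_K+t_1v_1+\dots+t_nv_n)$ in $t_1,\dots,t_n$ has a conjugate of absolute value $\gg QR^{-\tau d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all the inertial frames, together with the frames $(\ell_i^c\circ g^{-1})_i$ for $g\in G$. Give the latter the weights $w_i=\log a_i/(3\log R)$. There are at most $2|G|^2$ weighted frames in all. Let $\mathcal B$ be the space of complex polynomials that are balanced for every one of them. By Lemma \ref{count}(a), $\dim\mathcal B\ge\frac9{10}h$.

The inertial frames are permuted by Galois conjugation, and each form $\ell_i^c\circ g^{-1}$ is a scalar multiple of a rational form. Thus $\mathcal B$ is defined over $\QQ$. It is determined by $G$, by $c$, and by a set of exponents, so for given $n$ only finitely many spaces $\mathcal B$ occur. We fix a basis of integer polynomials in each of them.

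(i) We have $f(gz)=\sum_b\kappa_b\prod_i\ell_i^c(z)^{b_i}$, where $\kappa_b\ll\|f\|$ and all exponents are balanced. The coefficients of $f_g$ are the numbers $\kappa_b\prod_ia_i^{b_i}$, and
\[
\prod_ia_i^{b_i}=R^{3w\cdot b}\le R^{3(\bar w+\tau)d}=QR^{3\tau d}.
\]

(ii) Let $\theta\ne0$ be a coefficient. It is an algebraic integer. Let $p>n$ divide $D_K$, and let $\nu$ be any valuation of $\Qbar$ with $\nu(p)=1$. Expand $f$ in the frame given by Lemma \ref{inertia}. The coefficients of this expansion are $\nu$-integral, and the exponents are balanced. All coefficients of $\ell_i(y_K+\sum_st_sv_s)$ have valuation at least $w_i$. Hence
\[
\nu(\theta)\ge(\bar w-\tau)d=\Bigl(\frac{\ord_pD_K}{2n}-\tau\Bigr)d .
\]
This holds at every place above $p$. By the product formula, the geometric mean of the absolute values of the conjugates of $\theta$ is at least
\[
\prod_{p\mid D_K,\ p>n}p^{\,d\ord_p(D_K)/(2n)-\tau d}\ \gg\ D_K^{d/(2n)}R^{-\tau d}. \qedhere
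\]
\end{proof}

\section{A dimension bound for clusters of fields}

The two estimates in Lemma \ref{balanced} contain the same factor $Q$. A small gain from the proximity of the points $y_K$ is therefore enough to force many derivatives to vanish. Put
\[
\rho_j=R^{-20n\tau/j}\qquad(j_0\le j\le n).
\]

\begin{proposition}\label{cluster}
Let $j_0\le j\le n$. Let $S$ be a set of points $y_K$ belonging to fields of one type, and suppose that $u(S)$ has diameter at most $\rho_j$. Then $S$ lies in an algebraic subset of $\CC^n$ of dimension less than $j$, defined by polynomials of degree at most $d$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_j$ and $r=r_j$. We may assume that $S$ contains a point $y_0$. Let $U$ be the space of complex polynomials of degree at most $d$ whose derivatives of order at most $r$ all vanish on $S$. We claim that
\begin{equation}\label{dimU}
\dim U\ge h/2 .
\end{equation}

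Suppose not. Among the polynomials of Lemma \ref{balanced} we can then find $h'\ge h/3$ that are linearly independent modulo $U$. Let $P=\rho^{-d/n}\ge1$, and consider their combinations $f$ with integer coefficients in $[0,P]$. There are more than $P^{h'}$ of these.

To each $f$ attach the Taylor coefficients of order at most $k$ of all the $f_g$, $g\in G$, at the point $u(y_0)$. These are $J$ complex numbers, depending linearly on $f$. By (\ref{yK}) and Lemma \ref{balanced}(i), they are $O(PQR^{3\tau d})$. Cut the range of each real and each imaginary part into $\lfloor P^{n+1}\rfloor$ equal intervals. By Lemma \ref{count}(c), this produces at most $P^{2(n+1)J}\le P^{h'}$ boxes, so two combinations fall into the same box. Their difference is an integer combination $f\notin U$ with $\|f\|\ll P$, for which the $J$ Taylor coefficients are
\[
\ll P^{-n}QR^{3\tau d}=\rho^dQR^{3\tau d}.
\]
The remaining Taylor coefficients of the $f_g$ at $u(y_0)$ are $O(PQR^{3\tau d})$.

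Now let $y_K\in S$. Since $|u(y_K)-u(y_0)|\le\rho$, the derivatives of $f_g$ of order at most $r$ at $u(y_K)$ are
\[
\ll(\rho^d+P\rho^{k-r})\,QR^{3\tau d}\ll\rho^{dj/(4n)}\,QR^{3\tau d}=QR^{-2\tau d},
\]
where we used (\ref{gap}). Let $v_1,\dots,v_n\in\Lambda_K$ be the vectors attached to this particular field by Corollary \ref{type}. Let $\theta$ be the coefficient of a monomial of degree at most $r$ in $f(y_K+\sum_st_sv_s)$. As $f$ has rational coefficients, (\ref{galois}) shows that $\gamma(\theta)$ is the corresponding coefficient of
\[
f\Bigl(g_\gamma\bigl(y_K+\textstyle\sum_st_sv_s\bigr)\Bigr)=f_{g_\gamma}\Bigl(u(y_K)+\sum_st_su(v_s)\Bigr).
\]
The vectors $u(v_s)$ have length $O(1)$. Hence
\begin{equation}\label{upper}
|\gamma(\theta)|\ll QR^{-2\tau d}\qquad\text{for all }\gamma\in\Gal(\Qbar/\QQ).
\end{equation}
If $\theta\ne0$, however, Lemma \ref{balanced}(ii) gives
\begin{equation}\label{lower}
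|\gamma(\theta)|\gg QR^{-\tau d}\qquad\text{for some }\gamma .
\end{equation}
Since $R$ is large, we must have $\theta=0$. The vectors $v_s$ span $\CC^n$, so all derivatives of $f$ of order at most $r$ vanish at $y_K$. This holds for every point of $S$, and so $f\in U$. The contradiction proves (\ref{dimU}).

Let $Z\supset S$ be the common zero set of the derivatives of order at most $r$ of all elements of $U$. Suppose that $\dim Z\ge j$. After renumbering the coordinates, no nonzero polynomial in $z_1,\dots,z_j$ vanishes on $Z$. By (\ref{dimU}) and Lemma \ref{count}(b), some nonzero $f\in U$ has total degree at most $r$ in the variables $z_{j+1},\dots,z_n$. Choose a monomial in these variables, of maximal degree, that occurs in $f$. The corresponding partial derivative of $f$ is a nonzero polynomial in $z_1,\dots,z_j$ alone. It vanishes on $Z$, which is impossible.
\end{proof}

\section{A covering argument and proof of Theorem \ref{A}}

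We use two standard facts about algebraic sets.

First, let $Y\subset\RR^n$ be a real algebraic set of dimension at most $j$, defined by polynomials of degree at most $d$, and let $0<\rho\le\delta$. Then every subset of $Y$ of diameter at most $\delta$ is a union of
\begin{equation}\label{cover}
O_{n,d}\bigl((\delta/\rho)^j\bigr)
\end{equation}
sets of diameter at most $\rho$, see \cite{Won} or \cite[Chapter 5]{YC}. This applies to the real points of a complex algebraic set of complex dimension at most $j$ defined in degree at most $d$.

Second, an algebraic subset of $\CC^n$ of dimension at most $j$ contains $O(T^j)$ integer points with coordinates at most $T$ in absolute value, for $T\ge1$. Here the constant depends only on $n$ and on the sum of the degrees of the components. This follows by induction on $j$, slicing each component by the level sets of a coordinate that is not constant on it.

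\begin{restated}{Theorem \ref{A}}
For every transitive group $G\le S_n$ we have
\[
\Nram(G,R)\ll R^{\,C(\sqrt{nL}\,\log n+L^3)} .
\]
\end{restated}

\begin{proof}[Proof of Theorem \ref{A}]
There are $O(R)$ types, so it is enough to count the points $y_K$ of one type. Diameters will be measured in the coordinates $u$, in which these points form a bounded subset of $\RR^n$.

Suppose first that $j_0\le n$. Divide the points into $O(\rho_n^{-n})=O(R^{20n\tau})$ sets of diameter at most $\rho_n$. Then proceed successively for $j=n-1,\dots,j_0$. By Proposition \ref{cluster}, a set of diameter at most $\rho_{j+1}$ lies in an algebraic set of dimension at most $j$. By (\ref{cover}), it splits into
\[
O\bigl((\rho_{j+1}/\rho_j)^j\bigr)=O\bigl(R^{20n\tau/(j+1)}\bigr)
\]
sets of diameter at most $\rho_j$. At the end we have
\begin{equation}\label{pieces}
O\bigl(R^{20n\tau(1+\log n)}\bigr)
\end{equation}
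sets. By Proposition \ref{cluster} once more, each of them lies in an algebraic set $Z$ of dimension less than $j_0$, defined by polynomials of degree at most $d$. If $j_0>n$, the same conclusion holds with the single set $Z=\CC^n$.

Let $F=(F_1,\dots,F_n)$ be as in Lemma \ref{invariants}. The numbers $F_i(y_K)$ are algebraic integers, and they are rational by (\ref{galois}). Since $|y_K|\ll R^3$, they are $O(R^{3d_0})$. The Zariski closure of $F(Z)$ has dimension less than $j_0$, and its degree is $O(1)$ by B\'ezout's theorem. So $F(y_K)$ takes $O(R^{3d_0j_0})$ values for $y_K\in Z$. By (\ref{yK}), each $y_K$ is an isolated point of its fibre under $F$, and a fibre has at most $d_0^n$ isolated points.

Thus each of the sets counted in (\ref{pieces}) has $O(R^{3d_0j_0})$ elements. As $20n\tau=480\sqrt{nL}$ and $d_0j_0\le CL^3$, the theorem follows.
\end{proof}

\section{A nearly sharp exponent for primitive groups}

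Call a primitive group $G$ \emph{large} if
\[
(A_m)^t\le G\le S_m\wr S_t,\qquad m\ge3,\quad t\ge1,
\]
and $G$ acts on the $n=\binom ms^t$ sequences of $t$ subsets of size $s$ in $\{1,\dots,m\}$, for some $1\le s\le m/2$. We need two results on a primitive group $G$ of degree $n$ that is not large. By A.~Mar\'oti \cite{Mar}, either $|G|<n^{1+\log_2n}$ or $G$ is one of four Mathieu groups. By M.~Liebeck and J.~Saxl \cite{LS}, every element $g\ne1$ of $G$ moves at least $n/3$ points. The index of a permutation is at least half the number of points it moves. Hence
\begin{equation}\label{small}
L\le C(\log n)^2,\qquad \ind(G)\ge n/6 .
\end{equation}

\begin{restated}{Theorem \ref{B}}
Let $G\le S_n$ be primitive, with $G\ne A_n,S_n$. Then
\[
N(G,X)\ll X^{C(\log n)^2/\sqrt n}.
\]
For infinitely many $n$ there is such a group with $N(G,X)\gg X^{1/(3\sqrt n)}$ as $X\to\infty$.
\end{restated}

\begin{proof}[Proof of Theorem \ref{B}]
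Suppose that $G$ is not large. By (\ref{DR}) and (\ref{small}), a $G$-field with $D_K\le X$ has $R_K\ll X^{6/n}$. Theorem \ref{A} now bounds $N(G,X)$ with exponent
\[
\frac Cn\bigl(\sqrt n\,(\log n)^2+(\log n)^6\bigr),
\]
and this is at most an absolute constant times $(\log n)^2/\sqrt n$.

The treatment of large groups is due to Bhargava \cite{Bha}; we include a short argument. Since $G\ne A_n,S_n$, we have $(s,t)\ne(1,1)$. So either $t=1$ and $n\ge\binom m2$, or $t\ge2$ and $n\ge m^t$. In both cases $mt\le2\sqrt n$.

The group $G$ also acts faithfully and transitively on a set of $mt$ points, divided into $t$ blocks of size $m$. Write $\ind'$ for the index in this action. The $n$ objects of the original action are the subsets $W$ meeting each block in $s$ points. Let $g\in G$ move $q$ of the $mt$ points, and choose $W$ at random. If $gx\ne x$, then the event that $x\in W$ and $gx\notin W$ has probability at least $s/(2m)$. So the expected value of $|gW\setminus W|$ is at least $qs/(2m)$. Since $|gW\setminus W|\le st$, we have $gW\ne W$ with probability at least $q/(2mt)$. Therefore
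\[
\ind(g)\ge\frac{nq}{4mt}\ge\frac{\sqrt n}{8}\,\ind'(g).
\]
The second action associates with each $G$-field $K$ a field $K'$ of degree $mt$ with the same normal closure. Each $K'$ arises from $O(1)$ fields $K$. Comparing discriminants at the primes $p>n$ gives $D_{K'}\ll D_K^{8/\sqrt n}$. The upper bound now follows from (\ref{LOT}) in degree $mt$.

For the lower bound, let $G$ be $S_m$ acting on the $n=\binom m2$ pairs, with $m\ge5$. This action is primitive, and a transposition of $S_m$ has index $m-2$ in it. The index of a permutation is the least number of transpositions whose product it is, so $\ind(g)\le(m-2)\ind'(g)$ for all $g$. Hence $D_K\ll D_{K'}^{\,m-2}$. Every $S_m$-field $K'$ yields a $G$-field $K$, and each $K$ arises $O(1)$ times. By (\ref{Snlower}) we get $N(G,X)\gg X^{1/(2m-4)}$, and $2m-4\le3\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
For large $n$ the exponent in Theorem \ref{B} is less than $1/4$. Sum over the finitely many primitive groups of degree $n$ other than $A_n$ and $S_n$, and compare with (\ref{Snlower}).
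\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
We pass from polynomials to fields as in \cite{LT1}. A root $\alpha$ of one of our polynomials generates a field $K$ with $D_K\ll H^{2n-2}$. By Theorem \ref{B}, there are $O(H^{C\sqrt n(\log n)^2})$ such fields.

Fix $K$. The ideal $(\alpha)$ has norm at most $H$, so there are $O(H^{3/2})$ choices for it. All conjugates of $\alpha$ have absolute value between $1/(H+1)$ and $H+1$. The field $K$ has $O(1)$ roots of unity, and the nonzero vectors of its logarithmic unit lattice have length $\gg1$. Hence each ideal has $O((\log 2H)^n)$ admissible generators. So $K$ accounts for $O(H^2)$ polynomials.
\end{proof}

\section{An estimate for Galois fields}

Applied directly to a regular permutation group, Theorem \ref{A} gives the exponent $n^{-1/2+o(1)}$ in terms of the discriminant. We do better by treating each chief factor in an action of smaller degree. Induction over minimal normal subgroups is also the method of \cite{EV,LO2}.

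\begin{restated}{Theorem \ref{E}}
The number of Galois extensions $K/\QQ$ of degree $n$ with $D_K\le X$ is $O\bigl(X^{Cn^{-2/3}(\log n)^{5/2}}\bigr)$.
\end{restated}

\begin{proof}[Proof of Theorem \ref{E}]
Fix a group $G$ of order $n$. In the regular action $\ind(G)\ge n/2$. So the fields in question satisfy $R_K\le R$, for some $R\asymp X^{2/n}$. There are at most $R$ possible sets $\Sigma$ of ramified primes. Fix one, and let $\Pi$ be the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$.

We count the continuous surjections $\Pi\to G$ along a chief series, which has at most $\log_2n$ steps. Let $G'$ be a quotient of $G$, and let $M$ be a minimal normal subgroup of $G'$. It suffices to show that a given surjection $\Pi\to G'/M$ has
\begin{equation}\label{lifts}
O\bigl(R^{Cn^{1/3}(\log n)^{3/2}}\bigr)
\end{equation}
surjective lifts to $G'$. Note that, by Theorem \ref{A}, the quantity (\ref{lifts}) bounds the number of surjections from $\Pi$ onto any transitive group of order at most $n$ and degree at most $Cn^{2/3}$.

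Suppose first that $M=T^t$, with $T$ nonabelian simple. Then $T$ has a proper nontrivial subgroup whose orbit under $\Aut(T)$ has at most $C|T|^{2/3}$ elements. For $T=A_m$ with $m\ge7$, take a point stabilizer. For $T$ of Lie type, take a Sylow subgroup in the defining characteristic; by the order formulas, its order exceeds $|T|^{1/3}$. Only finitely many simple groups remain.

Regard this subgroup as lying in the first factor of $M$, and let $G'$ act on its conjugates. The action has degree at most $Ct|T|^{2/3}\le Cn^{2/3}$. Since $M$ is minimal normal and acts nontrivially, the kernel meets $M$ trivially. A lift is therefore determined by its composite with this action, and (\ref{lifts}) follows.

Suppose next that $M$ is abelian, of prime exponent $p$. Then $\Pi$ acts irreducibly on $M$ through a group $\Gamma\le\Aut(M)$, and $|\Gamma|\,|M|\le n$. Any two lifts differ by a continuous cocycle in $Z^1(\Pi,M)$, so it is enough to count these cocycles.

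Assume that $|M|\le n^{2/3}$. A cocycle defines a homomorphism $\Pi\to M\rtimes\Gamma$, whose image meets $M$ either in $0$ or in $M$. In the first case the cocycle factors through $\Gamma$, which leaves $O(1)$ possibilities. In the second case we have a surjection onto a transitive group of degree $|M|$. So (\ref{lifts}) holds.

Finally, assume that $|M|>n^{2/3}$, so that $|\Gamma|<n^{1/3}$. Let $K_0$ be the Galois field cut out by $\Pi\to\Gamma$. Let $V$ be the Galois group of the maximal abelian extension of $K_0$ of exponent $p$ unramified outside $\Sigma$ and $\infty$. Restriction maps $Z^1(\Pi,M)$ to $\Hom_\Gamma(V,M)$, with kernel $Z^1(\Gamma,M)$ of size $O(1)$. If $M^q$ is the largest power of $M$ that is a quotient module of $V$, then
\[
|\Hom_\Gamma(V,M)|=|\End_\Gamma(M)|^q\le|M|^q\le|V| .
\]
By class field theory, $|V|$ is at most the class number of $K_0$ multiplied by $O(1)^{|\Sigma|+1}$. The latter factor is $O(R)$, since the product of the primes in $\Sigma$ is at most $R$. By Minkowski's bound and (\ref{DR}), the class number is $\ll D_{K_0}\ll R^{|\Gamma|}$. Thus $|Z^1(\Pi,M)|\ll R^{\,n^{1/3}+1}$, and (\ref{lifts}) holds in this case too.
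\end{proof}

\end{document}
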